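\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pp}{\partial}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sn}{\mathsf{n}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Self-translating surfaces with prescribed ends]{Self-translating surfaces of finite topology in $\R^3$ with prescribed paraboloidal ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

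\begin{abstract}
We prove that any three, or any four, distinct vertical translates of the travelling paraboloid are the ends of a connected, properly embedded translator of the mean curvature flow of any prescribed genus $g\ge0$. As $g\to\infty$ these surfaces approach, at the rate $1/g$, the union of a travelling catenoid with a paraboloid or with a second catenoid. This removes the assumption of large genus from a theorem of D\'avila, del Pino and Nguyen, and prescribes the ends exactly. More generally, any $k\ge3$ translates are the ends of a translator of genus $(m-1)\lfloor (k-1)/2\rfloor$, for every $m\ge1$. The proof combines a degree computation with a decay estimate on the ends that is independent of the genus.
\end{abstract}

\maketitle

\section{Introduction}

A surface $M\subset\R^3$ is \emph{self-translating}, or a \emph{translator}, if $M+te_z$ moves by mean curvature. If $\nu$ is a unit normal and $H_M\nu$ is the mean curvature vector, this means
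\begin{equation}\label{eq}
H_M=\nu\cdot e_z .
\end{equation}
Translators model type II singularities of the flow, and those of finite topology are the natural candidates for limits of closed embedded surfaces. As Ilmanen \cite{Ilm} observed, the solutions of \eqref{eq} are the minimal surfaces of the metric $e^z\delta_{ij}$.

We use cylindrical coordinates $(r,\theta,z)$. The complete translators of revolution about the $z$-axis are of two kinds \cite{AW,CSS}. The {\bf travelling paraboloids}, or bowls, are the entire graphs
\[
\PP_a=\{z=F(r)+a\},\qquad F(0)=0,\quad F(r)=\tfrac12r^2-\log r+O(1).
\]
The {\bf travelling catenoids} are embedded annuli, determined by the radius and the height of their neck. Their ends are asymptotic to paraboloids $\PP_a$ and $\PP_b$ with $a<b$. We shall see that each such pair corresponds to exactly one catenoid, which we denote by $\WW_{a,b}$.

A translator with a single paraboloidal end is a paraboloid \cite{MSS,Her}. The first examples of finite positive genus have three ends. D\'avila, del Pino and Nguyen \cite{DDN} desingularized a transversal union $\PP\cup\WW$ by a bent Scherk surface. For small $\ve$ they obtained a translator with genus of order $1/\ve$ in the $\ve$-neighborhood of $\PP\cup\WW$. Smith \cite{Smi} obtained every genus $g\ge1$ by attaching three nearly coincident ends to a very small Costa--Hoffman--Meeks surface. Both constructions are singular perturbations: in the first the genus is large, and in the second the ends are close together. Sun and Wang \cite{SuW} construct translators with a prescribed end, but do not prescribe the topology.

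\subsection*{Main result: arbitrary ends and arbitrary genus}
We show that no small parameter is needed. Let $G_m$ be the group of order $2m$ generated by the reflections in the vertical planes containing $\{\theta=0\}$ and $\{\theta=\pi/m\}$.

\begin{theorem}\label{main}
Let $k\ge3$ and let $a_1<\dots<a_k$ be arbitrary real numbers. For every integer $m\ge1$ there is a connected, complete, properly embedded, $G_m$-invariant translator $M_m$ with $k$ ends and
\[
{\rm genus}\,(M_m)=(m-1)\Big\lfloor\frac{k-1}2\Big\rfloor .
\]
There are $R,C,c>0$, independent of $m$, such that $M_m\cap\{r\le R\}$ is compact and $M_m\cap\{r\ge R\}$ is the union of $k$ graphs
\[
z=F(r)+a_i+u_i,\qquad |u_i|+|\nabla u_i|\le Ce^{-cr^2}.
\]
\end{theorem}

Thus, for every position of the ends, \emph{every genus $g\ge0$ occurs when $k=3$ or $k=4$}, and genus zero occurs for all $k$. For large genus we recover the picture of \cite{DDN}.

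\begin{theorem}\label{limit}
Let $Z=\PP_{a_2}\cup\WW_{a_1,a_3}$ if $k=3$, and $Z=\WW_{a_1,a_3}\cup\WW_{a_2,a_4}$ if $k=4$. The Hausdorff distance between $Z$ and the surface $M_m$, which has genus $m-1$, is at most $C/m$.
\end{theorem}

A paraboloid $\PP_{a_2}$ meets $\WW_{a_1,a_3}$ only if $a_1<a_2<a_3$. Hence the case $k=3$ with $m$ large contains Theorem~1.1 of \cite{DDN}. We do not decide whether the remaining genera occur for all positions of $k\ge5$ ends, nor whether positive genus is possible with two paraboloidal ends.

\subsection{Sketch of the proof of Theorem \ref{main}}
We solve a Plateau problem and send its boundary to infinity. Let $\vp=\arctan F'(r)$ and
\[
T=\cos\vp\,e_r+\sin\vp\,e_z,\qquad f=z-F(r),\qquad \sigma=z+\log(r\sin\vp).
\]
For large $S$ we consider the circles $\Gamma_i=\PP_{a_i}\cap\{\sigma=S\}$. If $M$ is a compact surface bounded by them, with outward unit conormal $\eta$, we set
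\begin{equation}\label{kappa}
\kappa_i(M)=\frac1{2\pi}\int_{\Gamma_i}\eta\cdot T\,d\theta,\qquad \kappa(M)=\sum_{i=1}^k\kappa_i(M).
\end{equation}
For a translator, $\kappa$ turns out to be close to an integer, which counts the sheets of $M$ near its boundary. We call $M$ {\bf full} if $\kappa(M)>k-\frac12$. The first ingredient says that a full translator has no handles far away.

\begin{prop}\label{ends}
There are $\sigma_1,C,c>0$, depending only on $a_1,\dots,a_k$, with the following property. If $S>\sigma_1$ and $M$ is a full, compact, embedded translator with boundary $\bigcup\Gamma_i$, then $M\cap\{\sigma\ge\sigma_1\}$ consists of $k$ graphs $f=f_i(\sigma,\theta)$ over $[\sigma_1,S]\times S^1$. Their curvatures are bounded by $C$, and $|f_i-a_i|+|Df_i|\le Ce^{-c\sigma}$.
\end{prop}

Next we fix the topology. Let $p_i$ and $p_i'$ be the points of $\Gamma_i$ on the two \emph{faces} $\theta=0$ and $\theta=\pi/m$ of the wedge $\{0\le\theta\le\pi/m\}$.

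\begin{definition}\label{type}
A compact, embedded, $G_m$-invariant surface $M$ with boundary $\bigcup\Gamma_i$ is of {\bf type $k$} if its intersection $\Delta$ with the wedge is a closed disk with the following boundary. Besides the $k$ arcs lying in the $\Gamma_i$, there are $k$ arcs in the boundary of the wedge. They join $p_1$ to $p_2$, $p_2'$ to $p_3'$, $p_3$ to $p_4$, and so on, and the last one joins the remaining point of $\Gamma_k$ to $p_1'$. If $m\ge2$ we also require that $M$ meet the axis once if $k$ is odd, and not at all if $k$ is even.
\end{definition}

Such a surface is connected and meets the mirrors and the axis orthogonally. The condition is therefore open and closed under smooth convergence of embedded invariant surfaces. Counting cells gives $\chi(M)=m(2-k)$ for even $k$ and $\chi(M)=1-m(k-1)$ for odd $k$. So the genus is the one in Theorem~\ref{main}.

\begin{prop}\label{exist}
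If $S$ is large, then for every $m\ge1$ the circles $\Gamma_i$ bound a full translator of type $k$.
\end{prop}

We prove this with White's degree theory \cite{W87a,W89,HW}. The total degree is zero, but we show that the full surfaces have odd degree. The idea of splitting a vanishing degree according to the number of sheets and the curves in a mirror plane, and of computing it through the most symmetric solution, is used by Hoffman, Mart\'in and White \cite{HMW} for expanders with three ends. They used a related continuation method for translators in \cite{HMWa}. Our main new steps are Proposition~\ref{ends} and an induction from $k-2$ to $k$ boundary circles, which splits off a surface of Scherk type.

Section~\ref{s2} contains the geometric computations, and Section~\ref{s3} the proof of Proposition~\ref{ends}. Sections~\ref{s4} and~\ref{s5} lead to Proposition~\ref{exist}. The theorems are proved in Sections~\ref{s6} and~\ref{s7}.

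\section{Geometric computations}\label{s2}

\subsection{Self-translating rotationally symmetric surfaces}
The profiles of rotational translators are the geodesics of the metric
\[
\hat g=r^2e^{2z}(dr^2+dz^2)
\]
on the half-plane $r>0$. The slope $u$ of a graphical profile solves $u'=(1+u^2)(1-u/r)$, and every solution satisfies $u=r-1/r+O(r^{-3})$ at infinity \cite{CSS}. In particular
\begin{equation}\label{phi}
\vp'=1-\frac{\tan\vp}r=O(r^{-2}),\qquad r\cos\vp\to1 .
\end{equation}
The linearized equation has coefficient $-r+O(1)$. Hence $f$ has a limit on every rotational end, which we call its \emph{height}. The height depends smoothly on the initial data, and is strictly increasing in the initial slope. Distinct geodesics are never tangent, so $f$ is strictly monotone along the profile of a catenoid.

\begin{lemma}\label{wing}
The map that sends the radius and height of the neck of a travelling catenoid to the heights $(a,b)$ of its ends is an injective local diffeomorphism.
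\end{lemma}

\begin{proof}
Parametrize the profile by Euclidean arclength $t$, with $(r',z')=(\cos\vartheta,\sin\vartheta)$. Then $\vartheta'=\cos\vartheta-\sin\vartheta/r$. Rotational Jacobi fields solve $(re^z\zeta')'+re^z|A|^2\zeta=0$, and vertical translation gives the solution $\zeta_1=\cos\vartheta$. Differentiation shows that
\[
\zeta_2=\cos\vartheta\int_0^t\frac{e^{-z}}r\,dt-e^{-z}
\]
satisfies $re^z(\zeta_1\zeta_2'-\zeta_1'\zeta_2)=1$, so it is a second solution. Varying the neck radius produces a combination $\zeta$ with a nonzero coefficient of $\zeta_2$, because $\zeta_1$ vanishes at the neck. The variations of the two heights are the limits of $\zeta/\cos\vartheta$ as $t\to\pm\infty$. For $\zeta_2$ these limits differ by $\int_\R e^{-z}r^{-1}dt>0$. Therefore $b-a$, which depends only on the neck radius, has nowhere vanishing derivative.
\end{proof}

That every pair $a<b$ occurs will follow from Step 3 of Section~\ref{s7}.

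\subsection{A first variation formula}
Let $N=-\sin\vp\,e_r+\cos\vp\,e_z$. By \eqref{phi},
\[
\nabla f=\frac N{\cos\vp},\qquad\nabla\sigma=\frac T{\sin\vp},\qquad \dv T+T\cdot e_z=\frac1{r\cos\vp}>0 .
\]
So the Euclidean metric is $\sin^2\!\vp\,d\sigma^2+r^2d\theta^2+\cos^2\!\vp\,df^2$, and the regions $\{\sigma\le S\}$, which include the axis, are strictly mean convex for Ilmanen's metric. By the maximum principle, a compact translator bounded by the $\Gamma_i$ lies in the compact set $\{a_1\le f\le a_k,\ \sigma\le S\}$. Far from the axis, this set has thickness $O(1/r)$ and $\sigma\sim r^2/2$ on it.

On a translator we write
\[
\nu=p\,T+q\,e_\theta+w\,N,\qquad d\mu=\frac{d\mathcal H^2}{r\sin\vp}.
\]
Thus $|w|\,d\mu$ is the pullback of $d\sigma\,d\theta$.

\begin{lemma}\label{var}
Let $M$ be a compact translator bounded by coaxial horizontal circles. Let $\psi(\sigma,f)$ be Lipschitz and vanish near the axis. Then
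\[
\int_{\pp M}\psi\,\eta\cdot T\,d\theta=\int_M\big[\psi_\sigma(1-p^2)-\psi_f\,pw\tan\vp+\psi\,(\alpha p^2-\beta q^2)\big]d\mu,
\]
where $\alpha=r^{-1}\tan\vp\to1$ and $\beta=\sin\vp\,(\vp'\sin\vp+r^{-1}\cos\vp)=O(r^{-2})$ as $r\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq}, $\int_{\pp M}Y\cdot\eta=\int_M[\dv_MY+(\nu\cdot e_z)(\nu\cdot Y)]$ for every vector field $Y$. For $Y=T/r$ we have
\[
r\nabla Y=\Big(\vp'N-\frac Tr\Big)\otimes\nabla r+\frac{\cos\vp}r\,e_\theta\otimes e_\theta,\qquad \nabla r=\cos\vp\,T-\sin\vp\,N .
\]
So $r$ times the integrand equals
\[
-\vp'\sin\vp-(p\cos\vp-w\sin\vp)\Big(\vp'w-\frac pr\Big)-\frac{\cos\vp}r q^2+p\,(p\sin\vp+w\cos\vp).
\]
By \eqref{phi} the terms in $pw$ cancel. Using $w^2=1-p^2-q^2$, what remains is $(\alpha p^2-\beta q^2)/\sin\vp$. Now take $Y=\psi T/r$, and note that $\nabla_M\psi\cdot T=\psi_\sigma(1-p^2)/\sin\vp-\psi_f\,pw/\cos\vp$.
\end{proof}

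\subsection{Area bounds and limits}

\begin{lemma}\label{area}
A compact translator bounded by $k$ horizontal circles has area at most $Ck$ in every unit ball, with $C$ universal.
\end{lemma}

\begin{proof}
Let $\Phi(x,t)=(4\pi t)^{-1}\exp(-|x-x_0-te_z|^2/4t)$. Huisken's monotonicity computation \cite{Hui} for the surfaces $M-te_z$, with the boundary terms retained, gives
\[
\int_M\Phi(\cdot,1)\le\int_1^\infty\!\!\int_{\pp M}(\Phi+|\nabla\Phi|)\,dt .
\]
A circle at height $z(x_0)+b$ contributes at most $C\int_0^\infty t^{-1/2}e^{-(t-b)^2/8t}dt$. This integral equals $\sqrt{8\pi}\,e^{(b-|b|)/4}\le\sqrt{8\pi}$.
\end{proof}

We shall use three known facts. They concern embedded surfaces $M_n$ with locally bounded area, which are minimal for smoothly converging metrics.

\begin{itemize}
\item[(C1)] Suppose that the genus is bounded. Away from the boundaries, a subsequence converges to a smooth embedded minimal surface with multiplicity. The convergence is smooth off a discrete set, and smooth everywhere on components of multiplicity one \cite[Theorem 1.1]{W18}.
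\item[(C2)] Suppose in addition that the $M_n$ lie in a fixed compact set and in smoothly converging strictly mean convex domains, and that the limit domain contains no closed minimal surface. Suppose that the curves $\pp M_n$ lie on the boundaries of the domains and converge smoothly to an embedded curve. Then a subsequence converges smoothly up to the boundary, with multiplicity one \cite[Theorem 3]{W87b}, \cite[\S2]{HW}. Mean convexity is used only to get this convergence near each boundary curve.
\item[(C3)] If the $M_n$ converge as varifolds to a smooth surface with multiplicity one, the convergence is smooth. This also holds at a smoothly converging boundary curve \cite{A72,A75}.
\end{itemize}

The next lemma needs no bound on the genus.

\begin{lemma}\label{thin}
Suppose that the $M_n$ lie in shrinking neighborhoods of a smooth minimal surface $\Sigma$. Suppose that their boundary components converge smoothly to curves in $\Sigma$, any two of which are equal or disjoint. Then a subsequence converges as varifolds to $\Sigma$ with an integer multiplicity $\Theta\ge0$, locally constant off these curves.

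Let $T$ be a unit normal in $\Sigma$ to one of the curves, pointing from the side with multiplicity $\Theta_-$ to the side with multiplicity $\Theta_+$. The sum of $\eta\cdot T$ over the components converging to this curve tends weakly to $\Theta_--\Theta_+$. This integer has the parity of the number of those components.
\end{lemma}

\begin{proof}
The first variations are locally bounded, so the limit is integral by Allard's compactness theorem, and the constancy theorem applies \cite{A72}. The limit of the conormals follows from the convergence of first variations. By \cite{W09}, under such convergence the associated chains mod $2$ converge to the chain of the limit, provided their boundaries converge. This gives the parity.
\end{proof}

\section{Estimates on the ends}\label{s3}

In this section $M$ is a compact embedded translator of arbitrary genus bounded by the $\Gamma_i$. Until the last step, constants depend only on $k$ and a bound for $\max|a_i|$.

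Consider a sequence of such surfaces with $S\to\infty$, and translate them by points of $\PP_0\cap\{\sigma\le S\}$ that tend to infinity. By Lemmas~\ref{area} and~\ref{thin}, they subconverge to a vertical plane or half-plane with an integer multiplicity $\Theta$. This integer does not depend on the points. Indeed, a smoothly weighted area of $M$ in a unit ball depends continuously on the center, and is always close to an integer. Lemma~\ref{thin} at the boundary then gives $\kappa\to\Theta$. Hence:

\begin{lemma}\label{integer}
If $S$ is large, $\kappa(M)$ is within $1/4$ of an integer.
\end{lemma}

From now on $M$ is full, so that $\Theta=k$. Let $\tilde M$ be the union of $M$ with the surfaces $\PP_{a_i}\cap\{\sigma\ge S\}$. For compactly supported $\psi$, Lemma~\ref{var} gives
\begin{multline}\label{id}
\int_{\tilde M}\big[\psi_\sigma(1-p^2)-\psi_f\,pw\tan\vp+\psi(\alpha p^2-\beta q^2)\big]d\mu\\
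+\int_{\pp M}\psi\,(1-\eta\cdot T)\,d\theta=0 .
\end{multline}
Define the nonnegative measures
\[
\sP=p^2\mu+(1-\eta\cdot T)\,d\theta|_{\pp M},\qquad \sQ=q^2\mu .
\]
We identify measures on $\tilde M$ with their projections to the $(\sigma,\theta)$-cylinder. Let $\sn(\sigma,\theta)$ be the number of points of $\tilde M$ over $(\sigma,\theta)$, so that $|w|\mu=\sn\,d\sigma d\theta$. Put $I_j=\{j\le\sigma<j+1\}$ and $I_j^*=I_{j-1}\cup I_j\cup I_{j+1}$.

The term $\beta q^2$ in \eqref{id} has the wrong sign. To absorb it we need a bound for the area of the holes of $\tilde M$ in which $\sQ$ has a small coefficient.

\begin{lemma}\label{holes}
For every $\tau>0$ there are $K$ and $j_0$ such that, if $S\ge j_0$ and $j\ge j_0$,
\[
\int_{I_j}(k-\sn)\,d\sigma d\theta\le\tau\,\sQ(I_j^*)+K\,\sP(I_j^*).
\]
\end{lemma}

\begin{proof}
We use a stopping time argument, as in the Lipschitz approximation of varifolds. Let $r_j=\lfloor2\pi\sqrt{2j}\rfloor/2\pi$. In the coordinates $\sigma$, $y=r_j\theta$, $v=f/r_j$, the metric on the part of $\{a_1\le f\le a_k\}$ over $I_j^*$ tends to the standard one as $j\to\infty$. Within this proof we multiply all measures by $r_j$. We tile $I_j$ by unit squares in $(\sigma,y)$ and consider their half-open dyadic subsquares $B$. We write $tB$ for the concentric dilate and $|B|$ for the area. Set $\Lambda=16(k+1)$. By the discussion above, uniformly for unit squares as $j\to\infty$,
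\begin{equation}\label{top}
\mu(B)\to k,\qquad\mu(3B)\le\Lambda,\qquad(\sP+\sQ)(3B)\to0 .
\end{equation}

\emph{Blow-up.} Take a sequence of surfaces and squares with $j\to\infty$, $\mu(3B)\le\Lambda|B|$ and $\sP(3B)/|B|\to0$, and dilate so that $B$ has unit size. The total first variation of $\tilde M$ over $3B$ tends to zero. This follows from the Cauchy--Schwarz inequality, since $|H|\le|p|+\cos\vp$ and $|\eta-T|^2=2(1-\eta\cdot T)$.

By the monotonicity formula, the values of the dilated coordinate $v$ over $\frac52B$ are covered by a bounded number of unit intervals. Pass to a subsequence, group the intervals that stay at bounded distance from each other, and translate each group. In the limit we obtain finitely many stationary integral varifolds over the interior of $\frac52B$, each bounded in $v$ and with $p=0$.

Testing with fields $\xi(\sigma,y,v)\pp_\sigma$ shows that these varifolds are invariant in the direction $\pp_\sigma$. Testing with $\xi(\sigma,y)\pp_y$ shows that the projection of $w^2\mu=(1-q^2)\mu$ does not depend on $y$ either. So $w^2\mu$ converges to a constant density $\Theta$. The measures $|w|\mu$ converge to an integer-valued density, which is at least $\Theta$. If also $\sQ(3B)/|B|\to0$, then $\mu$, $|w|\mu$ and $w^2\mu$ have the same limit, and $\Theta$ is an integer.

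Call $B$ \emph{normal} if $\mu(3B)\le\Lambda|B|$ and both $\mu(B)/|B|$ and $|B|^{-1}\int_Bw^2d\mu$ are within $1/4$ of $k$. If $B'$ is a child of $B$, then $3B'\subset2B$. Arguing by contradiction, the blow-up gives the following for large $j$.
\begin{itemize}
\item[(a)] There is $\delta>0$ such that, if $B$ is normal and $(\sP+\sQ)(3B)\le\delta|B|$, then its children are normal.
\item[(b)] For each $\tau'>0$ there is $\delta'>0$ such that, if $B$ is normal and $\sP(3B)\le\delta'|B|$, then $\int_B(k-\sn)\le\tau'|B|$.
\end{itemize}
For (b), note that an integer which is at least $\Theta\ge k-\frac14$ is at least $k$.

\emph{Stopping time.} Let $\mathcal F$ be the family of maximal dyadic squares with $(\sP+\sQ)(3B)>\delta|B|$. By \eqref{top} and (a), these squares are normal, and so is every square not contained in one of them. Since $|w|\ge w^2$, Lebesgue's differentiation theorem gives $\sn\ge k$ almost everywhere off $\bigcup\mathcal F$. By Vitali's covering lemma, the squares of $\mathcal F$ have total area at most $C(\sP+\sQ)(I_j^*)/\delta$. Those with $\sP(3B)>\delta'|B|$ have total area at most $C\sP(I_j^*)/\delta'$. By (b),
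\[
\int_{I_j}(k-\sn)\le\frac{C\tau'}\delta(\sP+\sQ)(I_j^*)+\frac{Ck}{\delta'}\,\sP(I_j^*).
\]
Choose $\tau'=\tau\delta/C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ends}]
\emph{Step 1: decay of the tilt.} Write $\sP_j=\sP(I_j)$, $\sQ_j=\sQ(I_j)$ and
\[
J_j=2\pi k-\int_{I_j}(1-p^2)\,d\mu=\int_{I_j}(k-\sn)\,d\sigma d\theta+\int_{I_j}(|w|-1+p^2)\,d\mu .
\]
All three vanish for $j>S$. We have $|w|\le1-\frac12(p^2+q^2)$. So Lemma~\ref{holes} with $\tau=1/20$ gives, for $j\ge j_0$,
\begin{equation}\label{J}
J_j\le-\tfrac12\sQ_j+\tfrac1{20}\sQ(I_j^*)+(K+1)\sP(I_j^*).
\end{equation}
Define $\lambda>0$ by $\lambda':=e^\lambda-1=\frac1{16(K+1)}$. Enlarge $j_0$ so that $\alpha\ge\frac12$ and $e^\lambda|\beta|\le\lambda'/10$ for $\sigma\ge j_0-1$.

Use \eqref{id} with the piecewise linear function $\psi(\sigma)$ that equals $e^{\lambda j}$ at the integers $j\in[j_0,S+2]$ and vanishes at all other integers. Since $\int\psi'\,d\sigma=0$, we have $\int\psi'(1-p^2)\,d\mu=-\sum_j\psi'|_{I_j}J_j$. Put $X=\sum_{j\ge j_0}e^{\lambda j}\sP_j$ and $Y=\sum_{j\ge j_0}e^{\lambda j}\sQ_j$. Using \eqref{J} and $e^{-\lambda}+1+e^\lambda\le4$, we obtain
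\[
\tfrac12X-\tfrac{\lambda'}{10}Y\le C+\lambda'\sum_{j\ge j_0}e^{\lambda j}J_j\le C-\tfrac{\lambda'}2Y+\tfrac{\lambda'}5Y+\tfrac14X .
\]
The constants $C$ come from the band $I_{j_0-1}$ and do not depend on $S$. Hence
\begin{equation}\label{decay}
\sP_j+\sQ_j\le Ce^{-\lambda j}.
\end{equation}

\emph{Step 2: decay of the height.} Let $j_0\le j\le S$. Use \eqref{id} with $\psi=\xi(\sigma)\omega(f)$, where $\omega$ is Lipschitz, $\xi=1$ on $[j+1,S+2]$, $\xi=0$ off $[j,S+3]$, and $\xi$ is linear in between. On $I_l$ we have $\tan\vp\le C\sqrt l$, and $\mu(I_l)\le C$. So \eqref{decay} and the Cauchy--Schwarz inequality give
\begin{equation}\label{transport}
\Big|\int_{I_j}\omega(f)\,d\mu-2\pi\sum_i\omega(a_i)\Big|\le C_\omega\, e^{-\lambda j/3}.
\end{equation}
This is trivially true for $j>S$ as well.

Take $\omega=\dist(\cdot,\{a_i\})^2$. Suppose that $\omega(f)=d^2>0$ at a point of $M$ over $I_j$. Since $|\nabla f|\le Cr$, we have $\omega(f)\ge d^2/4$ on a ball of radius $d/(Cr)$ about that point. This ball misses $\pp M$, so by monotonicity its $\mu$-measure is at least $d^2/(Cr^3)$. Therefore $d^4\le Cr^3e^{-\lambda j/3}$.

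\emph{Step 3: conclusion.} The $a_i$ are distinct. So for $\sigma_1$ large, $M\cap\{\sigma\ge\sigma_1-3\}$ splits into $k$ disjoint parts. The $i$-th part contains $\Gamma_i$ and satisfies $|f-a_i|\le Ce^{-c\sigma}$. As at the beginning of this section, each part is close on the unit scale to a plane or half-plane with a constant integer multiplicity. Take in \eqref{transport} a function $\omega$ equal to $1$ near $a_i$ and to $0$ near the other heights. This shows that the multiplicity is one. By (C3), each part is a single graph with uniform estimates up to $\Gamma_i$. The bound for $Df_i$ follows by interpolation.
\end{proof}

\section{The degree, and surfaces of Scherk type}\label{s4}

\subsection{The degree modulo two}
Fix a compact surface with boundary and a finite symmetry group. Consider its equivariant minimal embeddings of class $C^{3,1/2}$, modulo reparametrizations fixing the boundary. By \cite{W87a,W89,W91} (see \cite[\S2]{HW} for the equivariant setting), they form a smooth Banach manifold, and restriction to the boundary is a smooth Fredholm map $\Pi$ of index zero. The kernel of $d\Pi$ consists of the invariant normal Jacobi fields that vanish on the boundary. The same holds with parameters in the metric.

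Let $\mathcal S$ be a compact, relatively open subset of a fiber of a smooth Fredholm map of index zero. It has a local degree $\deg\mathcal S\in\Z_2$, the parity of the number of preimages near $\mathcal S$ of a nearby regular value. This degree is additive, multiplicative under products, and zero if $\mathcal S$ is empty. It is constant along a homotopy if the sets $\mathcal S_t$ together form a compact, relatively open set of solutions.

We also need the following form of Borsuk's theorem.
\begin{itemize}
\item[(B)] If the symmetry group has index two in a group of isometries that preserves $\mathcal S$, then $\deg\mathcal S$ equals the degree, computed for the larger group, of the set of elements of $\mathcal S$ invariant under it.
\end{itemize}
To see this, choose an invariant finite-dimensional affine space of boundary values, transverse to $\Pi$ along $\mathcal S$. Restricting $\Pi$ to its preimage gives a $\Z_2$-equivariant map between manifolds of equal finite dimension, whose fixed sets also have equal dimension. Perturb this map equivariantly to make the value regular: first on the fixed set, then in the normal directions at the finitely many fixed solutions, and finally where the action is free. The solutions that are not fixed then come in pairs.

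\subsection{Four parallel circles}
Definition~\ref{type} makes sense in a flat product $\R^2\times S^1$ with coordinates $(s,z,\theta)$, where there is no axis. The length of the circle factor is arbitrary.

\begin{prop}\label{scherk}
Let $\Gamma_1,\dots,\Gamma_4\subset\R^2\times S^1$ be the circles over the vertices of a strictly convex quadrilateral, in cyclic order. The set of all minimal surfaces of type $4$ that they bound has degree $1$.
\end{prop}

\begin{proof}
The convex hull property holds in $(s,z)$, and the first variation of $s\pp_s+z\pp_z$ bounds the area. By (C2) we may move the vertices to $(0,-1)$, $(1,0)$, $(0,1)$, $(-1,0)$, after a reflection if necessary. Let $\theta_0=\pi/2m$. The commuting half-turns
\[
(s,z,\theta)\mapsto(s,-z,2\theta_0-\theta),\qquad(s,z,\theta)\mapsto(-s,z,2\theta_0-\theta)
\]
normalize $G_m$ and preserve the class of surfaces of type $4$. By (B), it suffices to count the surfaces invariant under both.

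Each half-turn acts on the disk $\Delta$ as an orientation-reversing involution, so it fixes an arc. Thus $\Delta$ contains the two diagonals of the square at $\theta=\theta_0$. They cut $\Delta$ into four congruent pieces. Take the piece containing the arc from $p_1$ to $p_2$, together with its mirror image in $\theta=0$. This is a minimal disk bounded by a skew hexagon in $\R^3$, and $(s+z,\theta)$ maps the hexagon bijectively onto the boundary of $[-1,1]\times[-\theta_0,\theta_0]$. By Rad\'o's theorem \cite{Nit}, the hexagon bounds exactly one minimal disk $D$, and $D$ is a graph. So there is at most one symmetric solution.

Conversely, $D$ is symmetric in $\theta$ by uniqueness, and its interior lies inside the triangular prism spanned by the hexagon. Its images under the group lie in prisms with disjoint interiors. By Schwarz reflection they form a smooth embedded surface of type $4$, a piece of Schwarz's CLP surface.

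Finally, an invariant normal Jacobi field that vanishes on the $\Gamma_i$ also vanishes on the diagonals, hence on $\pp D$. The Jacobi field $\nu\cdot(\pp_s-\pp_z)$ has one sign in $D$ and is nonzero at the vertices on $\Gamma_2$. So the first Dirichlet eigenvalue of $D$ is positive, and the solution is nondegenerate.
\end{proof}

By the isometry $\theta\mapsto\pi/m-\theta$, the proposition also holds with the two faces interchanged.

\section{Computation of the degree}\label{s5}

\subsection{A thin model}
Write $s$ for the radial coordinate, and give $\R^3$ the metric
\begin{equation}\label{model}
ds^2+\varrho(s)^2d\theta^2+dz^2 .
\end{equation}
Here $\varrho$ is smooth and nondecreasing, equal to $s$ near $0$, and constant for $s\ge1$. On any minimal surface the Laplacian of $s^2+z^2$ is at least $2$. This bounds areas and excludes closed minimal surfaces.

A \emph{configuration} consists of numbers $h_1<\dots<h_k$ and $s_1,\dots,s_k>2$ such that the $s_i$ are the values at $h_i$ of a strictly concave function. Configurations form a convex set. The circles
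\[
\Gamma_i=\{s=s_i,\ z=\ve h_i\}
\]
lie on the boundary of a solid of revolution with strictly convex cross-section. This solid and its dilates are strictly mean convex, so it contains every minimal surface that the circles bound.

Define $\kappa_i$ and fullness by \eqref{kappa} with $T=\pp_s$. As $\ve\to0$, Lemma~\ref{thin} applies with $\Sigma=\{z=0\}$, and the limit multiplicity is
\begin{equation}\label{mult}
\Theta(s)=\sum_{s_i>s}\lim\kappa_i .
\end{equation}
In particular $\kappa$ is close to an integer. Also, $\kappa_i$ is close to $\pm1$ whenever $s_i$ stays away from the other radii. These statements are uniform on compact sets of configurations. Together with (C2), they show that for small $\ve$ the full minimal surfaces of type $k$ have a degree $d_k$, independent of $\ve$ and of the configuration.

\begin{prop}\label{dk}
$d_k=1$ for all $k\ge1$ and $m\ge1$.
\end{prop}

\begin{proof}
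For $k=1$ the only solution is the horizontal disk, which is nondegenerate. For $k\ge2$ we place the points $(s_i,h_i)$ on the ellipse $s^2/L^2+h^2=1$, with $L=10$. We put the first $k-3$ on the lower half, the point with index $k-2$ at $(L,0)$, and the last two on the upper half. We arrange that $s_k$ is the smallest radius and that
\[
s_1<\dots<s_{k-3}<s_{k-1}<s_{k-2}=L,
\]
omitting indices less than $1$.

\medskip\emph{Step 1: reversing the last conormal.} The surfaces of type $k$ with $\kappa_1,\dots,\kappa_{k-1}>0$ form an open and closed set $\mathcal A$. It is the disjoint union of the full surfaces and of
\[
\mathcal B=\{\kappa_1,\dots,\kappa_{k-1}>0>\kappa_k\}.
\]
Move $(s_k,h_k)$ along the ellipse towards $(0,1)$. Since $s_k$ stays away from the other radii, $\mathcal A$ remains open and closed, for a fixed small $\ve$.

When $s_k$ is small enough, there is no connected solution. Otherwise, as $s_k\to0$ we would obtain a varifold in the solid ellipsoid that is stationary near the pole. By connectedness and monotonicity, its support would contain the pole. This contradicts strict mean convexity. Hence $\deg\mathcal A=0$, and $d_k=\deg\mathcal B$.

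Let $k=2$. By \eqref{mult} and monotonicity, the surfaces in $\mathcal B$ lie in the flat region $s>1$. By the convex hull property, $\mathcal B$ consists of the flat annulus, which is nondegenerate. So $d_2=1$. It remains to prove that $\deg\mathcal B=d_{k-2}$ for $k\ge3$.

\medskip\emph{Step 2: moving $\Gamma_k$ outwards.} For $k\ge4$, move $(s_k,h_k)$ along the upper half of the ellipse, from its original position, until $s_{k-3}<s_k<s_{k-1}$. We claim that $\mathcal B$ remains open and closed if $\ve$ is small.

If not, there is a sequence of solutions of type $k$, with $\ve\to0$, such that $\kappa_1,\dots,\kappa_{k-1}\ge0\ge\kappa_k$ and one of these numbers vanishes. By Lemma~\ref{thin}, along a subsequence $s_k\to s_i$ for some $i\le k-3$, and $\kappa_l\to1$ for $l\ne i,k$. Moreover $\kappa_i+\kappa_k$ tends to an even integer. One of its terms vanishes, so
\begin{equation}\label{zero}
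\kappa_i\to0,\qquad\kappa_k\to0 .
\end{equation}
By \eqref{mult}, the multiplicity on both sides of $s_i$ is $n=k-1-i\ge2$. By (C1), we can fix $s_*$ slightly less than $s_i$ so that $M\cap\{s=s_*\}$ consists of $n$ disjoint graphs $C_1,\dots,C_n$ over the circle, numbered upwards, along which $\nu$ is nearly vertical.

The Gauss--Bonnet theorem bounds $\int_M|A|^2$. Also, $A\to0$ locally uniformly off a closed set of zero area in the limit. Hence $\int_M|A|\to0$. By the coarea formula, the following holds for all $\theta\in(0,\pi/m)$ outside a set whose measure tends to zero. The slice of $M\cap\{s\ge s_*\}$ at angle $\theta$ is a $1$-manifold, on each component of which $\nu$ is constant up to $o(1)$. Furthermore, $\eta=\pp_s+o(1)$ at its endpoints on $\Gamma_{i+1},\dots,\Gamma_{k-1}$.

In such a slice, the arcs that start at $C_1,\dots,C_n$ are nearly horizontal, so $s$ increases along them. They are disjoint, and therefore end, in order, on $n$ of the $n+2$ circles $\Gamma_i,\dots,\Gamma_k$, with $\eta=\pp_s+o(1)$. The two remaining circles are joined by an arc disjoint from these, so they are consecutive. One of them belongs to $\Gamma_{i+1},\dots,\Gamma_{k-1}$. So this arc is also nearly horizontal, and $\eta=-\pp_s+o(1)$ at its other end, which must lie on $\Gamma_i$ or $\Gamma_k$. Only two patterns are possible:
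\begin{itemize}
\item[(I)] $C_1,C_2$ are joined to $\Gamma_i,\Gamma_{i+1}$, and $\eta\cdot\pp_s=1+o(1)$ on $\Gamma_i$;
\item[(II)] $C_1,C_2$ are joined to $\Gamma_{i+2},\Gamma_{i+3}$, and $\eta\cdot\pp_s=-1+o(1)$ on $\Gamma_i$.
\end{itemize}
By \eqref{zero}, both occur. Connecting two such slices along $C_1$ and along $C_2$, we get disjoint paths in $\Delta$ from $\Gamma_i$ to $\Gamma_{i+2}$ and from $\Gamma_{i+1}$ to $\Gamma_{i+3}$. This is impossible, because $\Delta$ is a disk on whose boundary the $\Gamma_l$ appear in cyclic order. The claim follows, and $\deg\mathcal B$ does not change.

\medskip\emph{Step 3: cutting along a single sheet.} Now the multiplicity is $1$ on $(s_{k-3},s_k)$, where we set $s_0=2$. Fix $s^-<s^+$ and a small $\delta>0$ with $I=[s^--\delta,s^++\delta]\subset(s_{k-3},s_k)$. By (C3), every $M\in\mathcal B$ is a single graph over $\{s\in I\}$, which tends smoothly to zero with $\ve$. Cutting the disk $\Delta$ across this graph, we see that
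\[
M_{\rm in}=M\cap\{s\le s^+\},\qquad M_{\rm out}=M\cap\{s\ge s^-\}
\]
have types $k-2$ and $4$. For $M_{\rm out}$ the new boundary curve is counted first, and the faces are interchanged if $k$ is odd.

We now decouple the two pieces. Let $\mathcal U$ be the open set of pairs $(M_{\rm in},M_{\rm out})$ of embedded minimal surfaces of these types, with boundaries near the present ones, that satisfy two conditions. First, $\kappa_l(M_{\rm in})>0$ for $l\le k-3$. Second, their parts in $\{s\in I\}$ are graphs of functions $u_{\rm in}$, $u_{\rm out}$ with $C^2$ norm less than $\delta$. For $t\in[0,1]$ we prescribe the circles $\Gamma_l$, and the new boundary curves
\begin{equation}\label{couple}
\begin{aligned}
\{s=s^+,\ z=t\,u_{\rm out}(s^+,\theta)\}&\quad\text{for }M_{\rm in},\\
\{s=s^-,\ z=t\,u_{\rm in}(s^-,\theta)\}&\quad\text{for }M_{\rm out}.
\end{aligned}
\end{equation}
The traces in \eqref{couple} are taken on interior curves, so their derivatives are compact operators. Thus the solutions form a fiber of a Fredholm map of index zero on $\mathcal U$, namely $\Pi\times\Pi$ minus $t$ times the traces.

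For small $\ve$, the set of solutions is compact in $\mathcal U\times[0,1]$. Indeed, the function $s^2/L^2+z^2/\ve^2$ has no interior maximum on either piece. Its value at a point of a new boundary curve is at most its value at an interior point of the other piece. So both pieces lie in the ellipsoid, and $|z|\le\ve$. By interior estimates, the curves \eqref{couple} converge smoothly to horizontal circles as $\ve\to0$. By Lemma~\ref{thin} and (C3), $u_{\rm in}$ and $u_{\rm out}$ tend smoothly to zero, and $\kappa_l\to1$ for $l\le k-3$. So solutions stay away from $\pp\mathcal U$. For fixed $\ve$, compactness follows from Schauder estimates near the new curves and from (C2) elsewhere.

At $t=1$, the minimal graphs $u_{\rm in}$ and $u_{\rm out}$ have the same boundary values on $\{s^-\le s\le s^+\}$, so they coincide there. The solutions thus correspond bijectively to the elements of $\mathcal B$. This remains true when the $\Gamma_l$ are slightly perturbed. The same argument for the linearized equation identifies the kernels. So the degree at $t=1$ is $\deg\mathcal B$.

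At $t=0$, the problem is a product. The points $(s_l,h_l)$ with $l\le k-3$, together with $(s^+,0)$, form a configuration. By Lemma~\ref{thin} and (C3), the first factor consists exactly of its full surfaces of type $k-2$. The four boundary circles of $M_{\rm out}$ lie in the flat region, over the vertices of a strictly convex quadrilateral. Any surface of type $4$ that they bound in $\R^2\times S^1$ lies in $\{s\ge s^-\}$. By Lemma~\ref{thin} it has multiplicity one on $(s^-,s_k)$, so it belongs to the second factor. Proposition~\ref{scherk} now gives $\deg\mathcal B=d_{k-2}\cdot1$.
\end{proof}

\subsection{Deformation to the model}

\begin{proof}[Proof of Proposition~\ref{exist}]
Fix $-\frac12<h_1<\dots<h_k<\frac12$. Fix $S$ so large that Lemma~\ref{integer} holds for all heights bounded by $1+\max|a_i|$. Then take $\ve$ small. We follow the full surfaces of type $k$ through four deformations.

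\begin{itemize}
\item[(i)] Move the heights $a_i$ linearly to $\ve h_i$.
\item[(ii)] Let $c$ go from $1$ to $0$ in the metric $e^{cz}\delta_{ij}$. Use the circles in which the minimal leaves $z=F(cr)/c+\ve h_i$ meet the boundary of
\[
\{e^{cz}\,r\sin\vp(cr)/c\le e^S\}.
\]
For $c>0$ this is a dilate of a sublevel set of $\sigma$, so it is strictly mean convex. The data are smooth at $c=0$. There the leaves are horizontal planes, and the domain is the cylinder $r^2\le L^2:=2e^S$.
\item[(iii)] Keeping the heights, move the circles with the boundaries of the domains $\{r^2/L^2+tz^2/\ve^2\le1\}$, $0\le t\le1$.
\item[(iv)] Deform the warping function linearly from $s$ to the function $\varrho$ in \eqref{model}.
\end{itemize}

Throughout, $T$ is the unit radial field tangent to the leaves. Areas are bounded independently of $\ve$, and there are no closed minimal surfaces. In (i)--(iii) this follows from $\dv_M(e^{cz}\nabla_Mr^2)\ge2e^{cz}$, and in (iv) from the function $s^2+z^2$. So (C2) gives compactness.

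Fullness is an open and closed condition in (i) by Lemma~\ref{integer}. In (ii)--(iv) the surfaces lie within $O(\ve)$ of a minimal leaf, so the same is true by Lemma~\ref{thin}. Hence the original set of full translators of type $k$ has degree $d_k=1$, and is not empty.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s6}

Fix $m$. Take the surfaces of Proposition~\ref{exist} and let $S\to\infty$. By Lemma~\ref{area} and (C1), a subsequence converges to a properly embedded translator $M_m\subset\{a_1\le f\le a_k\}$. By Proposition~\ref{ends}, in $\{\sigma>\sigma_1\}$ the limit consists of $k$ disjoint graphs, each of multiplicity one. There are no closed translators, so every component of $M_m$ enters this region. Hence the multiplicity is one everywhere and the convergence is smooth.

It follows that $M_m\cap\{\sigma\le\sigma_1+1\}$ has type $k$, and the rest of $M_m$ consists of $k$ annuli. Therefore $M_m$ is connected and has the stated genus and number of ends. Since $\sigma\sim r^2/2$, the estimates of Proposition~\ref{ends} give the description of the ends as vertical graphs, with constants independent of $m$.\qed

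\section{Proof of Theorem~\ref{limit}}\label{s7}

Let $k\in\{3,4\}$ and $h=1/m$. Each Hausdorff distance is finite, so it suffices to prove an $O(h)$ bound along a subsequence of any sequence $m\to\infty$. By Lemma~\ref{area} and monotonicity, $M_m$ has area at most $C\rho^2$ in balls of radius $\rho\le1$.

The part $\Delta$ of $M_m$ in the wedge is a topological quadrilateral. Its four \emph{sides} lie alternately on the two faces. Its \emph{corners} are the $k$ ends and, if $k=3$, the point on the axis. We call a connected subset of $\Delta$ \emph{short} if its diameter is $O(h)$.

\medskip\emph{Step 1: a junction and four arms.} We claim that each $x\in\Delta\cap\{r\le R+4\}$ is joined to each face by a short path. Suppose that the component $U$ of $\Delta\cap B_{Lh}(x)$ through $x$ misses a face, where $L$ is a large constant. The union of $U$ and its reflection in the other face has no boundary in $B_{Lh/2}(x)$. By monotonicity, $U$ has area at least $L^2h^2/C$. On the other hand, at least $L$ rotated copies of $U$ lie in a ball of radius $CLh$, so $U$ has area at most $CLh^2$. This bounds $L$ and proves the claim.

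Each point of a side in $\{r\le R\}$ is thus joined by a short path to one of the two adjacent sides, and both cases occur near the corners. By connectedness, some point is joined to both. So each pair of opposite sides is joined by a short path. These two paths must meet. Their union is a short set $X\subset\{r\le R+O(h)\}$ that meets all four sides. Let $y_m$ be the projection of a point of $X$ to the $(r,z)$ half-plane.

We call \emph{arms} the components of $\Delta\setminus X$ that contain the corners, and also their $G_m$-orbits. Different corners lie in different arms. Any other component misses one of the faces, so by the claim it lies within $O(h)$ of $X$. By the maximum principle, the arm at the axis satisfies
\begin{equation}\label{axisarm}
f=f(y_m)+O(h),\qquad r\le r(y_m)+O(h).
\end{equation}
On the arm of the $i$-th end, $f$ lies between $a_i$ and $f(y_m)$, up to $O(h)$.

\medskip\emph{Step 2: the arms follow geodesics.} Consider the arm of an end. Let $\gamma$ be the part of one of its sides from infinity to the first point on $X$, and let $\gamma^*$ be its other side. In $\{r\le R+3\}$ the arm lies within $O(h)$ of $\gamma$.

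Let $\gamma'\subset\gamma$ be a subarc of small diameter in $\{r_0\le r\le R+3\}$, where $r_0>0$ is fixed. Join its endpoints to $\gamma^*$ by short simple arcs, using $X$ if necessary. We may assume that these arcs meet $\pp\Delta$ only at their endpoints. Remove them from $\Delta$, and let $D$ be the union of the components that meet $\gamma'$. Then $D$ meets the face containing $\gamma$ only in $\gamma'$. By Step 1, $D$ lies within $O(h)$ of $\gamma'$.

The orbit of $\overline D$ is a compact translator. It projects into a small $\hat g$-convex disk, and its boundary projects to within $O(h)$ of the endpoints of $\gamma'$. Compare it with local foliations by rotational translators. The maximum principle shows that $\gamma'$ lies within $O(h)$ of the $\hat g$-geodesic segment joining its endpoints.

Now divide $\gamma$ by successive first exits from $\hat g$-balls of a small fixed radius, and apply this to pairs of consecutive subarcs. The inscribed geodesic polygon turns by $O(h)$ at each vertex. The last subarc, which may be shorter, stays within $O(h)$ of the geodesic through the preceding edge. Thus $\gamma$ advances along a single geodesic with error $O(h)$, for any bounded length, as long as it stays in $\{r_0\le r\le R+3\}$.

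\medskip\emph{Step 3: the limit.} Pass to a subsequence along which $y_m\to y$ and the arms converge as varifolds. The $i$-th end converges smoothly to a rotational end of height $a_i$. This end belongs to a catenoid or to $\PP_{a_i}$.

In the first case, $\gamma$ follows the catenoid inwards. It cannot return to $\{r\ge R+2\}$, so it stops at $y$. By the constancy theorem, the limit of the arm is a geodesic ray from $y$, with multiplicity one.

In the second case, we claim that $y\in\PP_{a_i}$. Otherwise the limit $V$ of the arm is stationary near $\PP_{a_i}$ and lies on one side of it. By the strong maximum principle \cite{SoW}, the support of such a varifold either contains $\PP_{a_i}$ or is disjoint from it. Apply this to $V$, and then to $V-\PP_{a_i}$, which vanishes far away. It follows that the union of the support of $V$ and the circle over $y$ is disconnected, which is false. So $y\in\PP_{a_i}$, and by Step 1 the limit of the arm is supported in $\PP_{a_i}$.

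The second case occurs for at most one $i$. In particular $y$ lies on a catenoid, and so off the axis. The limit of $M_m$ therefore consists of $k$ rays from $y$, with distinct unit initial directions $\tau_i$, and of $\Theta$ copies of the bounded part of the paraboloid through $y$. Stationarity gives $\sum\tau_i=\Theta\,T$, and $k+\Theta$ is even by \cite{W09}. As the $\tau_i$ are distinct, $\Theta<k$.

Four unit vectors in the plane with zero sum form two opposite pairs. If $k=3$, then $\Theta=1$. The bounded part is the limit of the arm at the axis, and we put $\tau_4=-T$. If $k=4$ and $\Theta=2$, then the second case occurs, so one $\tau_i$ equals $T$. The other three add up to $T$, so one of them also equals $T$, which is impossible. Hence $\Theta=0$ when $k=4$.

In either case, $\tau_1,\dots,\tau_4$ form two opposite pairs. The limit is the union of two complete rotational translators that cross transversally over $y$. By (C3), the arms converge smoothly away from this circle. They are disjoint, so there is no other crossing. A single crossing forces the height of the paraboloid to lie between those of the catenoid if $k=3$, and the heights of the two catenoids to alternate if $k=4$. Thus the limit is $Z$.

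\medskip\emph{Step 4: the rate.} The $i$-th end oscillates in $z$ by $O(h)$ on $\{r=R+1\}$. The height of a rotational end is continuous and strictly increasing in the initial slope. So there is a rotational end of height $a_i$, close to the limit one, through a point of this curve. By the maximum principle, the two graphs differ by $O(h)$ on $\{r\ge R+1\}$.

Together with Step 2, this shows that the whole arm lies within $O(h)$ of a geodesic ray $c_i$ from $y_m$, of height $a_i+O(h)$. If $k=3$, then by \eqref{axisarm} the fourth arm lies within $O(h)$ of the bounded part $c_4$ of the paraboloid through $y_m$. Let $\tau_i^m$ be the $\hat g$-unit initial directions of the $c_i$. We claim that
\begin{equation}\label{balance}
\tau_1^m+\dots+\tau_4^m=O(h).
\end{equation}

Fix $\rho$ small and $L$ large, and let $d$ denote the distance to $y_m$. At a distance $d\in[Lh,\rho]$, the area ratio of an arm on the scale $d/2$ is close to an integer, by Lemma~\ref{thin}. This integer is $1$ at $d=\rho$, hence for all such $d$ by continuity. So the arm is a graph there over the surface generated by $c_i$. The gradient estimate for the difference of two solutions bounds its slope by $Ch/d$.

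Extend a unit vector $Y_0$ at $y_m$ to a field $Y$ that is parallel along the radial geodesics of $\hat g$. Then $\hat\nabla Y=O(d)$, and $\hat\nabla Y$ vanishes in the radial direction. Let $\xi(d)$ be a cut-off function equal to $1$ for $d\le\rho/2$ and to $0$ for $d\ge\rho$. We use $\xi Y$, extended by rotation, in the first variation of $\int e^zd\mathcal H^2$. For a tangent plane spanned by $e_\theta$ and a $\hat g$-unit vector $\tau$, the integrand is $\hat g(\hat\nabla_\tau(\xi Y),\tau)$. In general, the integrand is even in $q=\nu\cdot e_\theta$.

The region $d\le Lh$ has area $O(h)$. The region $Lh\le d\le\rho/2$ contributes at most
\[
C\int_{Lh}^\rho\Big(t\cdot\frac ht+\frac{h^2}{t^2}\Big)dt=O(h).
\]
The region $\rho/2\le d\le\rho$ contributes $-2\pi\sum_i\hat g(Y_0,\tau_i^m)+O(h)$. The total is zero, which proves \eqref{balance}.

The sum of two unit vectors is orthogonal to their difference, and the two limit curves are transversal. So \eqref{balance} implies that each of the two nearly opposite pairs has sum $O(h)$. Each pair of the $c_i$ therefore lies within $O(h)$ of a complete rotational translator, whose heights differ from the prescribed ones by $O(h)$. By Lemma~\ref{wing}, this translator is within $O(h)$ of the corresponding part of $Z$. Thus $M_m$ lies within $O(h)$ of $Z$. Conversely, each arm is connected and runs from $X$ to its corner, so by symmetry every point of $Z$ is within $O(h)$ of $M_m$.\qed

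\begin{thebibliography}{99}

\bibitem{A72} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{A75} W. K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975), 418--446.

\bibitem{AW} S. Altschuler and L. F. Wu, \emph{Translating surfaces of the non-parametric mean curvature flow with prescribed contact angle}, Calc. Var. PDE 2 (1994), 101--111.

\bibitem{CSS} J. Clutterbuck, O. Schn\"urer and F. Schulze, \emph{Stability of translating solutions to mean curvature flow}, Calc. Var. PDE 29 (2007), 281--293.

\bibitem{DDN} J. D\'avila, M. del Pino and X. H. Nguyen, \emph{Finite topology self-translating surfaces for the mean curvature flow in $\R^3$}, Adv. Math. 320 (2017), 674--729.

\bibitem{Her} O. Hershkovits, \emph{Translators asymptotic to cylinders}, arXiv:1805.10553.

\bibitem{HMWa} D. Hoffman, F. Mart\'in and B. White, \emph{Translating annuli for mean curvature flow}, Adv. Math. 455 (2024).

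\bibitem{HMW} D. Hoffman, F. Mart\'in and B. White, \emph{Expanders for mean curvature flow and counterexamples to Ilmanen's genus-reduction conjecture}, arXiv:2605.09657.

\bibitem{HW} D. Hoffman and B. White, \emph{On the number of minimal surfaces with a given boundary}, Ast\'erisque 322 (2008), 207--224.

\bibitem{Hui} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

\bibitem{Ilm} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994), no. 520.

\bibitem{MSS} F. Mart\'in, A. Savas-Halilaj and K. Smoczyk, \emph{On the topology of translating solitons of the mean curvature flow}, Calc. Var. PDE 54 (2015), 2853--2882.

\bibitem{Nit} J. C. C. Nitsche, \emph{Lectures on minimal surfaces, Vol. 1}, Cambridge University Press, 1989.

\bibitem{Smi} G. Smith, \emph{On complete embedded translating solitons of the mean curvature flow that are of finite genus}, Anal. PDE 17 (2024); arXiv:1501.04149.

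\bibitem{SoW} B. Solomon and B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989), 683--691.

\bibitem{SuW} A. Sun and Z. Wang, \emph{On mean curvature flow translators with prescribed ends}, arXiv:2301.08224.

\bibitem{W87a} B. White, \emph{The space of $m$-dimensional surfaces that are stationary for a parametric elliptic functional}, Indiana Univ. Math. J. 36 (1987), 567--602.

\bibitem{W87b} B. White, \emph{Curvature estimates and compactness theorems in $3$-manifolds for surfaces that are stationary for parametric elliptic functionals}, Invent. Math. 88 (1987), 243--256.

\bibitem{W89} B. White, \emph{New applications of mapping degrees to minimal surface theory}, J. Differential Geom. 29 (1989), 143--162.

\bibitem{W91} B. White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. 40 (1991), 161--200.

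\bibitem{W09} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009), 41--62.

\bibitem{W18} B. White, \emph{On the compactness theorem for embedded minimal surfaces in $3$-manifolds with locally bounded area and genus}, Comm. Anal. Geom. 26 (2018), 659--678.

\end{thebibliography}

\end{document}
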